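\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}

\title[Ricci curvature estimates]{Ricci curvature estimates for
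K\"ahler--Ricci flows and shrinkers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We bound the Ricci curvature of the K\"ahler--Ricci flow and of its
singularity models pointwise, in every dimension. The main results are:
\begin{enumerate}
\item a Type~I bound for the Ricci curvature at every finite-time
singularity on a compact K\"ahler manifold;
\item a bound for the Ricci curvature of every K\"ahler--Ricci shrinker,
depending only on the dimension;
\item a Schauder estimate for the complex Hessian on noncollapsed
polarized K\"ahler manifolds with bounded Ricci curvature.
\end{enumerate}
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Finite-time singularities of the K\"ahler--Ricci flow
$\partial_t\omega=-\Ric(\omega)$ are modeled on K\"ahler--Ricci
shrinkers and their singular analogues. Here a \emph{shrinker} is a
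complete K\"ahler manifold $(X^n,\omega)$ with a function $f$ such that
$\nabla^{1,0}f$ is holomorphic and
\[
 \Ric(\omega)+\ddb f=\omega,\qquad R_\omega+|\partial f|^2=f+n.
\]
A basic question about both flows and shrinkers is how much of the
curvature is controlled at the natural scale.

The scalar curvature is controlled. Perelman proved this for the
anticanonical flow on a Fano manifold \cite{ST}, and Jian--Song \cite{JS}
recently proved that $|R|\le C/(T-t)$ at every finite-time singularity.
The full curvature tensor obeys such a bound on surfaces
\cite{CCHZ,XZ}, but not in general \cite{LTZ}. For the Ricci tensor there
are integral estimates, such as the $L^4$ bound of Tian--Zhang \cite{TZ}
on Fano manifolds. Our first result is the pointwise bound.

\begin{theorem}\label{int:flow}
Let $\omega(t)$, $t\in[0,T)$, be a maximal K\"ahler--Ricci flow on a
compact K\"ahler manifold $X$, with $T<\infty$. There is a constant $C$
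such that
\[
 |\Ric(\omega(t))|_{\omega(t)}\le\frac{C}{T-t}
 \qquad\text{on }X\times[0,T).
\]
\end{theorem}

The initial metric is arbitrary and the volume may collapse. The
shrinking $\mathbb P^n$ shows that the rate is sharp.

For shrinkers, Zhang \cite{Z} bounded the entropy from below in terms of
the dimension, and Li--Zhang \cite{LZ} used this to prove that
$0\le R_\omega\le C_n$. Shrinker surfaces have bounded curvature
\cite{LW2}; see \cite{LOQW} for curvature estimates on threefolds. In
arbitrary dimension we obtain the following uniform estimate.

\begin{theorem}\label{int:shrinker}
There is a constant $C_n$ such that every K\"ahler--Ricci shrinker of
complex dimension $n$ satisfies $|\Ric(\omega)|_\omega\le C_n$.
\end{theorem}

Thus shrinkers, and Type~I rescalings of compact flows, are noncollapsed
spaces with two-sided Ricci bounds around every base point. The structure
theory of such spaces applies to them directly. We record two
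consequences.

\begin{corollary}\label{int:cor}
\leavevmode
\begin{enumerate}
\item In Theorem~\ref{int:flow}, we have
$\int_{B_t(x,r)}|\Rm|^2\,\omega(t)^n\le Cr^{2n-4}$ for all $x$, $t$ and
$r\le\sqrt{T-t}$.
\item On an $n$-dimensional shrinker,
$\int_{B(x,r)}|\Rm|^2\,\omega^n\le C_nr^{2n-4}$ for all $x$ and $r\le1$,
and $|\Rm|$ grows at most polynomially.
\end{enumerate}
\end{corollary}

Both theorems come from one elliptic estimate. Call a pointed K\"ahler
manifold $(M^n,\omega,p)$ \emph{$v$-admissible} if
\begin{enumerate}
\item[(A1)] $B(p,1)$ is relatively compact, has volume at least $v$, and
$|\Ric|\le1$ on it;
\item[(A2)] $M$ carries a complete K\"ahler metric, a Hermitian
holomorphic line bundle with curvature $\omega$, and a smooth volume form
that equals $\omega^n$ on $B(p,1)$ and has Ricci form at least $-\omega$.
\end{enumerate}
For example, (A2) holds on a complete polarized manifold with
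$\Ric\ge-\omega$.

\begin{theorem}\label{int:schauder}
Let $(M^n,\omega,p)$ be $v$-admissible and $0<\alpha<1$. Every smooth
real function $u$ on $B=B(p,1)$ satisfies
\[
 |\ddb u|(p)\le C(n,v,\alpha)
 \bigl(\|u\|_{L^\infty(B)}+\|\Delta u\|_{C^\alpha(B)}\bigr).
\]
\end{theorem}

To prove this we follow the distance from $u$ to the pluriharmonic
functions through all scales. On a Calabi--Yau cone, harmonic functions
of subquadratic growth are pluriharmonic, but those of quadratic growth
need not be \cite{HS,CS}. The iteration is therefore critical, and it
loses a factor $1+o(1)$ at each almost conical scale. We show that the
loss is bounded by the size of $q=|\partial\rho|^2-\rho$, where $\rho$ is
a normalized local K\"ahler potential. Two estimates then make the losses
summable. The first is a \L ojasiewicz inequality with exponent one,
valid at cones with singular links. It controls $\nabla\nabla\rho$ and
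misses summability by a logarithm. The second says that, on average over
scales, $q$ is smaller than $\nabla\nabla\rho$ by a definite power.

Several ingredients have a history. Our treatment of holomorphic
functions near cones follows Donaldson--Sun \cite{DS2}. Iterations modulo
pluriharmonic functions appear in \cite{HS,CS}, and a parabolic analogue
for one-forms appears in \cite{JS,LZ}. The weighted $\db$-estimate is of
the type found in \cite{DF,Ber}. Colding--Minicozzi \cite{CM} proved a
\L ojasiewicz inequality at cones with smooth links. Ours is instead a
quantitative form of the volume minimization of Martelli--Sparks--Yau
\cite{MSY}. To pass from Theorem~\ref{int:schauder} to the other two
theorems we use the recent results \cite{HX,JS,LZ,Z}, stated in
Section~\ref{sec:ricci}.

Section~\ref{sec:cones} sets up ranges of almost conical scales.
Section~\ref{sec:potentials} constructs the potentials and proves the
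estimates involving $q$. Section~\ref{sec:loj} contains the
\L ojasiewicz inequality. Theorem~\ref{int:schauder} is proved in
Section~\ref{sec:schauder} and applied in Section~\ref{sec:ricci}.
Section~\ref{sec:conj} poses two further problems.

\section{Conical ranges and holomorphic functions}\label{sec:cones}

We write $\Delta=g^{j\bar k}\partial_j\partial_{\bar k}$ and integrate
functions against $\omega^n$. Lengths are normalized so that a K\"ahler
cone has $\omega=\ddb r^2$. We freely use the standard analysis on
noncollapsed balls with bounded Ricci curvature: the Sobolev, mean value
and weak Harnack inequalities, the gradient estimate, and volume
convergence and Rellich compactness under Gromov--Hausdorff convergence.

\subsection{Limits of admissible manifolds}
Multiplying $\omega$ by a positive integer preserves admissibility, with
$v$ replaced by $c(n)v$.

\begin{proposition}[Donaldson--Sun]\label{prop:DS}
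\leavevmode
\begin{enumerate}
\item There are $r_0,C>0$, depending on $n$ and $v$, such that in a
$v$-admissible manifold $B(p,r_0)$ lies in a Stein domain
$U\subset B(p,\frac12)$ on which $\omega=\ddb\varphi$ with
$|\varphi|\le C$.
\item A pointed limit of $v$-admissible manifolds is a normal complex
space near its base point. The convergence is $C^{1,\alpha}$ off a closed
singular set of codimension at least four. A holomorphic function near
the base point is, on a smaller ball, a uniform limit of holomorphic
functions.
\item Suppose that rescalings by factors tending to infinity converge to
a metric cone $\cC$, based at its vertex. Then $\cC$ is a normal affine
variety, and $\ddb r^2$ is a smooth Ricci-flat metric on its smooth
locus. Its coordinate ring is $\cA=\bigoplus_w\cA_w$, where $\cA_w$
consists of the holomorphic functions homogeneous of degree $w$. The
degrees are algebraic numbers. Every element of $\cA$ is a locally
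uniform limit of holomorphic functions.
\end{enumerate}
\end{proposition}

See \cite[Theorems~1.1, 1.2 and Section~2]{DS2}, and \cite{CN} for the
codimension. The Einstein condition imposed in \cite{DS2} can be replaced
by a two-sided Ricci bound \cite{DS1,LS1,LS2}. The proofs use the
manifold outside $B(p,1)$ only through H\"ormander's estimate for powers
of the line bundle, and (A2) supplies this estimate \cite{Dem}. The same
method trivializes a power of the canonical bundle $K$.

\begin{lemma}\label{lem:Omega}
There are $r_1,C>0$, depending on $n$ and $v$, with the following
property. On a $v$-admissible manifold there are $\nu\le C$ and a nowhere
vanishing holomorphic section $\Omega^\nu$ of $\nu K$ over $B(p,r_1)$
such that $F:=\log|\Omega|^2$ satisfies $|F|+|\nabla F|\le C$. Moreover
$\ddb F=\Ric$.
\end{lemma}

\begin{proof}
Suppose that $M_i$ has no such section with $r_1=1/i$ and $C=i$. Multiply
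the metrics by integers $k_i\to\infty$ with $k_i\le\sqrt i$, and pass to
a limit. Now $\Ric\to0$ uniformly, so $K$ is flat on the regular set of
the limit. Given $\delta>0$, choose a cutoff $\vartheta$, compactly
supported in the regular set, with $\nabla\vartheta$ and $1-\vartheta$ of
norm at most $\delta$ in $L^2(B(p,\frac12))$. The holonomy of $K$ near
its support is a character of a finitely generated group, so it has
powers arbitrarily close to the trivial character. Hence some $\nu K$ has
a unit section $s_0$ there with $|\nabla s_0|\le\delta$.

Transplant $\vartheta s_0$ to $M_i$ and correct it by H\"ormander's
estimate on $U$ with weight $e^{-\varphi}$. Since $\nu\Ric\to0$, the
constants do not depend on $\nu$ when $i$ is large. We obtain a
holomorphic section $s$ with $\||s|-1\|_{L^2(U)}\le C\delta$. As
$\db\nabla s=O(\nu|\Ric||s|)$, Moser iteration bounds $|s|$ and
$|\nabla s|$ on $B(p,r_0/2)$ independently of $\delta$. For small
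$\delta$ it follows that $\frac12\le|s|\le2$ on $B(p,r_0/4)$. Scaling
back gives a contradiction.
\end{proof}

A locally bounded pluriharmonic function on the regular part of a ball
about the vertex of $\cC$ has an expansion
\begin{equation}\label{eq:expansion}
 \textstyle\sum_w\Re h_w,\qquad h_w\in\cA_w.
\end{equation}
Indeed, it is harmonic across the singular set, and its homogeneous
components are pluriharmonic. A component $u$ of degree $w>0$ is the real
part of the holomorphic function $\frac2w(r\partial_r)^{1,0}u$.
Components of different degrees are orthogonal for every radial weight.

\subsection{Conical ranges}\label{ss:ranges}
An interval $[a,b]$ with integer endpoints is an \emph{$\eta$-conical
range} at $p$ if $a\ge2/\eta$ and the Bishop--Gromov ratio of
$B(p,e^{-s})$ varies by at most $\eta$ for $s\in[a-1/\eta,b+1/\eta]$.

From here until Proposition~\ref{prop:sum} we fix a sequence of
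$v$-admissible manifolds $M_i$ with $\eta_i$-conical ranges, where
$\eta_i\to0$. We rescale so that the range is $[0,S]$, $S=S_i$, and pass
to a convergent subsequence. The index $i$ is usually omitted. Statements
hold for all large $i$, and constants are independent of $i$ and of the
scale. The symbol $o(1)$ tends to zero as $i\to\infty$, uniformly in the
scale.

To work \emph{at scale $s$} means to divide $\omega$ by $\tau=e^{-2s}$;
then $B_R$ is the ball of radius $R$ about $p$. At scale $s$ we multiply
$\Omega$ by a constant so that $F(p)=0$. On every fixed ball,
\begin{equation}\label{eq:small}
 |\Ric|\le o(1)e^{-2s},\qquad |\nabla F|\le o(1)e^{-s}.
\end{equation}

By \cite{CC}, all limits taken at scales $s_i\in[0,S_i+1]$ are cones with
the same volume ratio. They form a compact connected set. The $k$-th
degree of $\cA$, counted with multiplicity, is continuous on this set and
takes algebraic values, so it is constant; see \cite[Section~3]{DS2} and
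\cite[Corollary~2]{LS2}. Let $\Sigma$ be the common discrete set of
degrees.

At scale $0$ there are potentials $\varphi$ for $\omega$, on balls of
radii tending to infinity, with $\varphi(p)=0$ and $\varphi\to r^2$. To
see this, apply Proposition~\ref{prop:DS}(1) at a large fixed radius. The
limiting potential differs from $r^2$ by a series \eqref{eq:expansion}.
Subtract lifts of its partial sums and take a diagonal sequence.

Let $\|h\|_k$ be the root mean square of $h$ over $B(p,e^{-k})$.

\begin{lemma}\label{lem:V}
For $w\in\Sigma$ there are spaces $V_w$ of holomorphic functions, on
balls of radii tending to infinity, with the following properties.
\begin{enumerate}
\item At any sequence of scales in $[0,S+1]$, orthonormal bases of $V_w$
subconverge locally uniformly to an orthonormal basis of $\cA_w$. In
particular, $\|z\|_k=e^{w+o(1)}\|z\|_{k+1}$ for $z\in V_w$.
\item Put $\delta_k(h)=\inf_{z\in V_w}\|h-z\|_k$. There are $L$ and $C$
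such that, for $L\le j\le S-L$ and every smooth $h$ on $B_{e^L}$ at scale
$j$,
\begin{equation}\label{eq:three}
 \delta_j(h)\le\tfrac14\max_{k=j\pm L}e^{w(k-j)}\delta_k(h)
 +C\|\db h\|_{L^2(B_{e^L})}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For holomorphic $h$ on a cone, $\log\|h\|_k$ is convex in $k$, strictly
so unless $h$ is homogeneous. For $w'\notin\Sigma$, compactness therefore
gives
\begin{equation}\label{eq:circle}
 \|h\|_k\le e^{w'}\|h\|_{k+1}
 \quad\Longrightarrow\quad
 \|h\|_{k+1}\le e^{w'}\|h\|_{k+2}
\end{equation}
on $M_i$, for $0\le k\le S$. Let $W_w$ be spanned by lifts at scale $0$
of a homogeneous basis of $\cA_{\le w}$. Its elements satisfy the first
inequality for $k=0$ and any fixed $w'>w$, hence for all $k$. So its
orthonormal bases at any scale converge to orthonormal sets in
$\cA_{\le w}$. By counting dimensions, these are bases.

Let $V_w$ be the orthogonal complement in $W_w$, at scale $S$, of the
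lifts of lower degree. It converges to $\cA_w$ at that scale. For fixed
$w'<w$, its nonzero elements violate the first inequality in
\eqref{eq:circle} at $k=S$, hence at every $k\le S$. This proves (1).

Suppose that (2) fails with $C\to\infty$. Subtract from $h$ its best
approximation at scale $j-L$, and normalize the maximum to be one. Then
$\db h\to0$ in $L^2$. For a cutoff $\vartheta$ we have
$\|\partial(\vartheta h)\|_{L^2}=\|\db(\vartheta h)\|_{L^2}$, so $h$
converges in $L^2$ on smaller balls to a holomorphic function. Let $h'$
be its part orthogonal to $\cA_w$. Then
$e^{2wk}\|h'\|_k^2=\sum_{w'\ne w}c_{w'}e^{2(w-w')k}$ with $c_{w'}\ge0$.
This sum is at most $1$ at $k=\pm L$ and at least $1/16$ at $k=0$. That
is impossible if $L$ is large in terms of the gap of $\Sigma$ at $w$.
\end{proof}

For $0\le j\le S$ and a uniformly bounded sequence $f_j\ge0$, put
\[
 d_j=1+\min(j,S-j),\qquad \bar f_j=\sum_k(1+|j-k|)^{-3}f_k.
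\]
Young's inequality gives, for $T\ge1$,
\begin{equation}\label{eq:young}
 \sum_{d_j\ge2T}\bar f_j^{\,2}\le C\sum_{d_j\ge T}f_j^2+CT^{-3}.
\end{equation}
If $A_j\ge0$ is uniformly bounded, iteration gives the implication
\begin{equation}\label{eq:iterate}
 A_j\le\tfrac12\max_{|k-j|\le L}A_k+C\max_{|k-j|\le L}f_k\ \ (d_j>L)
 \quad\Longrightarrow\quad A_j\le C'(\bar f_j+d_j^{-2}).
\end{equation}

\section{Normalized potentials and a weighted H\"ormander estimate}
\label{sec:potentials}

We choose a potential at each scale and measure in two ways how far it is
from a cone potential. One measure controls the change of volume and the
other controls the growth of harmonic functions. The section ends by
comparing them.

\subsection{Potentials and volume}
Fix a smooth function $\chi$ that equals $1$ on $(-\infty,\frac12]$,
vanishes on $[1,\infty)$, and has $\chi'<0$ in between. Put
\[
 \cP=\Bigl\{h-h(p):h\in\bigoplus_{0<w\le2}V_w\Bigr\}.
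\]
For a potential $\rho$ of $\omega$, write
\[
 Z=\nabla^{1,0}\rho,\qquad q=|\partial\rho|^2-\rho,\qquad
 \mu=(\nabla_j\nabla_k\rho).
\]
At scale $s$ we divide $\rho$ and $q$ by $\tau$; the field $Z$ is
unchanged. Since $\rho_{j\bar k}=g_{j\bar k}$, in a unitary frame we have
\begin{equation}\label{eq:q}
 q_{\bar k}=\rho_j\rho_{\bar j\bar k},\qquad
 \nabla_j\rho_{\bar j\bar k}=R_{j\bar k}\rho_{\bar j},\qquad
 \Delta q=|\mu|^2+\Ric(Z,\bar Z).
\end{equation}
Integrals involving $\chi(\rho)$ or its derivatives are taken over $B_2$.

\begin{lemma}\label{lem:rho}
There is a smooth family $\rho_s\in\varphi+\Re\cP$, $0\le s\le S+1$, such
that $\int h\chi(\rho_s)=0$ at scale $s$ for all $h\in\cP$. At any
sequence of scales, $\rho_s\to r^2$ locally uniformly. Before rescaling,
\begin{equation}\label{eq:drift}
 \partial_s\rho_s=2\Pi_sq_s,
\end{equation}
where $\Pi_s$ is the orthogonal projection onto $\Re\cP$ for the weight
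$-\chi'(\rho_s/\tau)$.
\end{lemma}

\begin{proof}
The linearization of the equations is the Gram matrix of $\Re\cP$ for
this weight, up to sign. The implicit function theorem gives
$\rho_0=\varphi+o(1)$. It continues the family as long as
$|\rho_s-\dist(p,\cdot)^2|\le\frac1{10}$ on $B_2$ at scale $s$.

Suppose that this holds up to $s_i$, and take a limit at scale $s_i$.
Expand $\lim\rho_{s_i}-r^2$ as in \eqref{eq:expansion}. There is no
constant term, since $\rho_s(p)=0$. The terms of degree greater than two
are shared by $\lim\rho_{s_i-t}$, for every fixed $t\ge0$ with
$t\le s_i$. If $s_i\to\infty$, they have at most quadratic growth and so
vanish. If $s_i$ is bounded, they vanish because $\varphi\to r^2$. The
remaining part $f$ satisfies $\int f(\chi(r^2+f)-\chi(r^2))=0$, so $f=0$
by the monotonicity of $\chi$. This proves both existence and
convergence.

For holomorphic $h$, the divergence theorem applied to
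$h\chi(\rho)\bar Z$ gives
\begin{equation}\label{eq:div}
 \int h\bigl(n\chi+(\rho+q)\chi'\bigr)=0.
\end{equation}
Differentiating $\tau^{-n}\int h\chi(\rho/\tau)=0$ now yields
$\int h\chi'\,(q+\tau\partial_\tau\rho)=0$ for $h\in\cP$. This is
\eqref{eq:drift}.
\end{proof}

Computing each norm at scale $s$, define
\begin{gather*}
 Q_j=\sup_{s\in[j,j+1]}\Bigl(\|q_s\|_{L^2(B_4)}
      +\sup_{B_4}|\Ric|^{1/2}\Bigr),\qquad
 \sigma_j=\sup_{s\in[j,j+1]}\|\mu_s\|_{L^2(B_4)},\\
 \ep_j=\sigma_j+Q_j+d_j^{-1}.
\end{gather*}
The gradients of the potentials are bounded, and $q=0$ on a cone, so
$Q_j=o(1)$. Integrating the last identity of \eqref{eq:q} against a
cutoff function of $\rho$ gives $\sigma_j=o(1)$. By \eqref{eq:drift}, if
$s,s'\in[j-L,j+L+1]$, then $\rho_{s'}-\rho_s=2\Re h$ with $h\in\cP$. On
every fixed ball at scale $j$,
\begin{equation}\label{eq:change}
 \|h\|_{C^1}+\|\nabla^2h\|_{L^2}\le C_L\max_kQ_k,
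\end{equation}
where $k$ ranges over unit intervals $[k,k+1]$ covering $[s,s']$.

Define the corrected volume at scale $s$ by
\[
 \Theta(s)=\int\bigl(\chi(\rho_s)+\chi'(\rho_s)q_s\bigr).
\]
Then $\Theta(s)=\Theta_*+o(1)$, where $\Theta_*=\int_{\cC}\chi(r^2)$ is
the same for all limit cones.

\begin{lemma}\label{lem:Theta}
For $0\le j\le S-3$ we have
$\Theta(j+1)-\Theta(j)\ge c\sigma_{j+3}^2-C\sum_{k=j}^{j+3}Q_k^2$.
\end{lemma}

\begin{proof}
Keep the unscaled $\rho$ fixed. By \eqref{eq:div}, the derivative of
$\Theta$ in $\log\tau$ is
\[
 -\int(n\chi'+\rho\chi'')q=-\int\chi\,\Delta q+\int\chi''q^2.
\]
If $\rho$ varies by a pluriharmonic $f$, then $q$ varies by $2\Re Zf-f$.
Since $\int\chi'Zf=0$, the variation of $\Theta$ is $\int\chi''fq$. Thus
\eqref{eq:q} and \eqref{eq:drift} give
$\Theta'(s)=2\int\chi|\mu_s|^2+O(Q_j^2)$ for $s\in[j,j+1]$. For
$s'\in[j+3,j+4]$, the ball $B_4$ at scale $s'$ lies in the set where
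$\chi(\rho_s)=1$. Now apply \eqref{eq:change}.
\end{proof}

\subsection{Growth modulo pluriharmonic functions}
At scale $s\in[j,j+1]$, put $t=1-\rho_s$ and $D=\{t>0\}\cap B_2$. Write
$L^2(t)$ for $L^2(D,t\omega^n)$. Both the constant $\frac12$ and the last
term in the next estimate will be needed.

\begin{lemma}\label{lem:hormander}
Let $u\in L^2(t)$ be smooth, real, and orthogonal to all pluriharmonic
functions in $L^2(t)$. Then
\[
 \frac12\int_D|\partial u|^2t^2\ge(1-CQ_j)\int_Du^2t
 +\frac c{\ep_j^2}\Bigl(\int_Duqt\Bigr)^2.
\]
\end{lemma}

\begin{proof}
Put $A^2=\int_D|\partial u|^2t^2$, which we may assume finite, and
$k=\sup_D|\Ric|\le Q_j^2$. We first work on the strongly pseudoconvex
domain $\{t>\eta\}$, for a regular value $\eta>0$. Let $\beta$ be a
$(0,1)$-form in the domain of $\db^*$, smooth up to the boundary. Set
\[
 b=\rho_j\beta_{\bar j},\qquad
 \delta_m\beta=-t^{-m}\nabla_j(t^m\beta_{\bar j}).
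\]
The Morrey--Kohn--H\"ormander identity \cite{Hor} with weight $t^3$ has a
nonnegative boundary term. Hence
\[
 \int\Bigl(|\bar\nabla\beta|^2-k|\beta|^2+\frac{3|\beta|^2}t
 +\frac{3|b|^2}{t^2}\Bigr)t^3
 \le\int\bigl(|\db\beta|^2+|\delta_3\beta|^2\bigr)t^3.
\]
Since $\delta_3\beta=\delta_2\beta+b/t$, we have
$|\delta_3\beta|^2\le\frac32|\delta_2\beta|^2+3|b|^2/t^2$. Therefore
\begin{equation}\label{eq:basic}
 (2-k)\int|\beta|^2t^2+\frac23\int|\bar\nabla\beta|^2t^3
 \le\int|t\delta_2\beta|^2t+\frac23\int|\db\beta|^2t^3.
\end{equation}
Here $t\delta_2$ is the adjoint of $\db\colon L^2(t)\to L^2(t^2)$.

By \eqref{eq:q},
$\nabla_j\bigl((t^3-\eta^3)\rho_{\bar j\bar k}\bigr)
=-3t^2q_{\bar k}+O(kt^3)$. Pair this with $\beta$ and integrate by parts;
there is no boundary term. For $a\in\mathbb R$ we get
\[
 \Bigl|\int\langle\db(u+aq),\beta\rangle t^2\Bigr|
 \le(A+C|a|k)\Bigl(\int|\beta|^2t^2\Bigr)^{\frac12}
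 +C|a|\sigma_j\Bigl(\int|\bar\nabla\beta|^2t^3\Bigr)^{\frac12}.
\]
By Cauchy--Schwarz, the square of this is at most the right side of
\eqref{eq:basic} times
\[
 \Lambda=\tfrac12(1+Ck)A^2+Ca^2\ep_j^2.
\]
Such forms $\beta$ are dense in the graph norm. The usual duality
argument, followed by a weak limit as $\eta\to0$, gives a holomorphic $h$
on $D$ with $\int_D|u+aq-h|^2t\le\Lambda$. Since $u\perp h$, this implies
$\int_Du^2t+2a\int_Duqt\le\Lambda$. Optimizing in $a$ proves the lemma.
\end{proof}

For a real function $u$, which we also divide by $\tau$ at scale $s$,
define the seminorm
\[
 \mathsf N(u,s)^2=\inf\Bigl\{\int_D(u-f)^2t:
 f\text{ pluriharmonic on }D\Bigr\}.
\]
The infimum is attained. Let $u_s=u-f$ be the minimizer.

\begin{proposition}\label{prop:growth}
If $u$ is harmonic on $B_2$ at scale $j$, then
\[
 \mathsf N(u,j+1)^2\le(1+CQ_j)\mathsf N(u,j)^2
 -\frac c{\ep_j^2}\int_j^{j+1}\Bigl(\int_Du_sq_st\Bigr)^2ds.
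\]
\end{proposition}

\begin{proof}
Before rescaling, $\tau^{n+3}\mathsf N^2$ equals
$\mathsf M(\tau)=\inf_f\int(u-f)^2(\tau-\rho)_+$. By \eqref{eq:drift},
$\partial_\tau(\tau-\rho)\ge1-CQ_j>0$, so $\mathsf M$ is nondecreasing.
Take a point where it is differentiable and rescale so that $\tau=1$
there. The minimizer at $\tau=1$ is a competitor at smaller $\tau$, so
Fatou's lemma gives
\[
 \mathsf M'\ge(1-CQ_j)\int_Du_s^2.
\]
In particular $u_s\in L^2(D)$. Integrate $\Delta u_s^2=2|\partial u_s|^2$
against $(t-\eta)_+^2$ and let $\eta\to0$. This gives
\[
 \int_D|\partial u_s|^2t^2=\int_Du_s^2\bigl(1+q-(n+1)t\bigr).
\]
Since $\Delta q\ge-CQ_j^2$, the mean value inequality gives
$\sup_Dq\le CQ_j$. Lemma~\ref{lem:hormander} now yields
\[
 \mathsf M'\ge(n+3-CQ_j)\mathsf M
 +c\ep_j^{-2}\Bigl(\int_Du_sq_st\Bigr)^2.
\]
As $\mathsf M$ is monotone, we may integrate this inequality.
\end{proof}

\subsection{The gain for $q$}
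For an integer $T\ge1$, put
\[
 \mathsf E(T)=\sum_{d_j\ge T}\ep_j^2,\qquad
 \mathsf Q(T)=\sum_{d_j\ge T}Q_j^2,\qquad
 \mathsf m(T)=\max_{d_j\ge T}\ep_j.
\]
These are zero if there is no such $j$. The function $q$ is harmonic up
to a quadratic error, so Proposition~\ref{prop:growth} can be applied to
$q$ itself.

\begin{proposition}\label{prop:gain}
With $\kappa=1/(n+1)$, we have
$\mathsf Q(4T)\le C\mathsf m(T)^{\kappa/2}\mathsf E(T)+CT^{-3}$.
\end{proposition}

\begin{proof}
Put $G(s)=\mathsf N(q_s,s)$ and $G_j^2=\int_j^{j+1}G(s)^2ds$. Note that
$G\le C\ep_j$ on $[j,j+1]$.

\emph{Step 1: the part of $q$ that is not pluriharmonic.}
At scale $j$, let $u$ be the harmonic function on $B_3$ with
$u-q_j\in W^{1,2}_0(B_3)$. By \eqref{eq:q},
\[
 \|u-q_j\|_{L^1}\le C\|\Delta q_j\|_{L^1}\le C\ep_j^2,\qquad
 \|\nabla(u-q_j)\|_{L^2}\le\|\nabla q_j\|_{L^2}\le C\ep_j.
\]
Nash's inequality gives
\begin{equation}\label{eq:replace}
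 \|u-q_j\|_{L^2(B_3)}\le C\ep_j^{1+\kappa}.
\end{equation}
For $s\in[j,j+1]$, write $\rho_s-\rho_j=2\Re h$. Then
\begin{equation}\label{eq:qchange}
 q_s-q_j=2\Re(Z_jh-h)+|\partial h|^2.
\end{equation}
By \eqref{eq:change}, $\|\db(Z_jh)\|_{L^2}\le C\ep_j^2$. So by
H\"ormander's estimate on $\{\rho_j<3\}\cap B_2$, the function $q_s-q_j$
is pluriharmonic there up to $O(\ep_j^2)$ in $L^2$. Consequently
\[
 \mathsf N(u,s)=G(s)+O(\ep_j^{1+\kappa}),\qquad
 \int_Du_sq_st=G(s)^2+O(\ep_j^{2+\kappa}).
\]
Insert this in Proposition~\ref{prop:growth} and use
$x^2/\ep_j^2\ge2\theta x-\theta^2\ep_j^2$. For $0<\theta\le2$ we obtain
\begin{equation}\label{eq:G}
 c\theta G_j^2\le G(j)^2-G(j+1)^2+C(\theta^2+\ep_j^\kappa)\ep_j^2.
\end{equation}

\emph{Step 2: the pluriharmonic part.}
We claim that there are $L$ and $C$ such that, for $d_j>L$,
\begin{equation}\label{eq:Q}
 Q_j\le\tfrac12\max_{|k-j|\le L}Q_k
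 +C\max_{|k-j|\le L}(G_k+\ep_k^{1+\kappa}).
\end{equation}
Fix a large $L$ and suppose that this fails with $C\to\infty$. Let $M$
denote the first maximum, so that the second is $o(M)$. The Ricci term in
$Q_k$ is at most $e^{-k}\le Cd_k^{-1-\kappa}$, and so it is $o(M)$ too.

By \eqref{eq:replace}, $q_{j-L}/M$ subconverges in $L^2$ to a harmonic
function $\hat q$ on $B_2$ at scale $j-L$. By \eqref{eq:drift} and
\eqref{eq:qchange}, $(\rho_s-\rho_{j-L})/M$ and $q_s/M$ converge,
uniformly in $s$, to functions $f_s$ and $\hat q_s$ with
\[
 \hat q_s=\hat q+(r\partial_r-1)f_s,\qquad
 \partial_sf_s=2\Pi\hat q_s.
\]
Since $G_{j-L}=o(M)$, these functions are pluriharmonic on $B_{1/3}$ at
scale $j-L$. Expand $\hat q_s$ as in \eqref{eq:expansion}. If $w=0$ or
$w>2$, the component of degree $w$ is independent of $s$, and its norm at
scale $s$ is proportional to $e^{(2-w)s}$. If $0<w\le2$, the component is
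proportional to $e^{2(w-1)s}$, and its norm at scale $s$ is proportional
to $e^{ws}$.

All these exponents have modulus at least some $\gamma>0$ determined by
$\Sigma$. The components are orthogonal, and the norm of $\hat q_s$ on
$B_4$ at scale $s$ is at most one for $|s-j|\le L-3$. Hence
$\limsup(Q_j/M)^2\le2e^{-2\gamma(L-4)}$. For large $L$ this contradicts
$Q_j\ge M/2$.

\emph{Step 3: summation.}
We may assume that some $d_j\ge4T$. Then $\mathsf m=\mathsf m(T)$ lies in
$[1/T,2]$. Choose $j_0<S/2$ with $T\le d_{j_0}<2T$ and
$\ep_{j_0}^2\le\mathsf E(T)/T\le\mathsf m\,\mathsf E(T)$. Sum
\eqref{eq:G} from $j_0$ to the last index with $d_j\ge2T$, taking
$\theta=\mathsf m^{\kappa/2}$. This gives
$\sum_{d_j\ge2T}G_j^2\le C\mathsf m^{\kappa/2}\mathsf E(T)$. The
proposition follows from \eqref{eq:Q}, \eqref{eq:iterate} and
\eqref{eq:young}.
\end{proof}

\section{A \L ojasiewicz inequality for the volume}\label{sec:loj}

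The field $Z$ is almost holomorphic. We express the volume, up to a
linear error, as a convex rational function of the weights of $Z$. We
then show that these weights almost minimize that function.

\begin{theorem}\label{thm:loj}
There is a constant $C$ such that
$|\Theta(j)-\Theta_*|\le C\bar\ep_j$ for $0\le j\le S$.
\end{theorem}

\subsection{Approximate eigenfunctions}
At scale $j$, put $\langle h,h'\rangle=\int h\bar h'\chi(\rho_j)$. The
operator $Z=Z_j$ is symmetric on holomorphic functions. Indeed,
integration by parts gives
\begin{equation}\label{eq:symmetric}
 \langle Zh,h'\rangle=\int\langle\partial h,\partial h'\rangle_\omega\,
 \chi_1(\rho_j),\qquad\chi_1(x)=\int_x^\infty\chi.
\end{equation}

\begin{lemma}\label{lem:eigen}
Fix $w\in\Sigma$. For $j\ge3$, the space $V_w$ has an orthonormal basis
each of whose elements satisfies
$\|Zz-\lambda z\|_{W^{1,2}(B_3)}\le C_w\bar\ep_j$ for some
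$\lambda\in\mathbb R$.
\end{lemma}

\begin{proof}
Let $A_k$ be the supremum of $\delta_k(Z_kz)/\|z\|_k$ over $z\in V_w$.
These numbers are bounded by the gradient estimate. Apply
\eqref{eq:three} to $h=Z_jz$. We have $|\db h|\le|\mu_j||\partial z|$,
and \eqref{eq:change} controls $Z_j-Z_{j\pm L}$ and $\mu_j-\mu_{j-L}$.
Thus the hypothesis of \eqref{eq:iterate} holds with $f_k=\ep_k$, and
$A_k\le C\bar\ep_k$.

Using $k=j-2$, we see that for unit $z$ the function $Zz$ is within
$C\bar\ep_j$ of its orthogonal projection to $V_w$ in $L^2(B_4)$. The
bound on $\db(Zz)$ improves this to $W^{1,2}(B_3)$. By
\eqref{eq:symmetric} the compression of $Z$ to $V_w$ is Hermitian, and we
take an eigenbasis.
\end{proof}

Suppose that Theorem~\ref{thm:loj} fails along scales $j=j_i$. With
$E=\bar\ep_j$, this means that
\begin{equation}\label{eq:contra}
 |\Theta(j)-\Theta_*|/E\longrightarrow\infty.
\end{equation}
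Then $E\to0$ and $d_j\ge1/E\to\infty$. For the rest of the section we
work at scale $j$ and pass to a limit cone $\cC$. Constants may depend on
this subsequence.

Choose $w_0$ so that $\cA$ is generated in degrees at most $w_0$. Let
$z_1,\dots,z_N$ be the union of the bases in Lemma~\ref{lem:eigen} for
$0<w\le w_0$. We may assume that $z=(z_a)$ converges to an embedding
$\cC\subset\C^N$. Let $\mathbf w=(w_a)$ be the vector of degrees and
$\lambda=(\lambda_a)$ the vector of eigenvalues. Then
$\lambda\to\mathbf w$.

\subsection{The volume function}
\begin{lemma}\label{lem:toric}
There are a smooth real function $\Psi$ on $\C^N$ and integers
$m_I\ge0$, indexed by the $n$-element subsets of $\{1,\dots,N\}$ and
independent of $i$, with the following property. Put
$y_a=z_a\partial_a\Psi$. For $\xi\in\mathbb R^N$ near $\mathbf w$, both
on $\cC$ and on $M_i$, we have $\xi\cdot y>1$ on $B_2\setminus B_1$ and
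\[
 \int_{B_2}\chi(\xi\cdot y)(\ddb\Psi)^n
 =\mathsf V(\xi):=c_0\sum_I\frac{m_I}{\prod_{a\in I}\xi_a},
\]
where $c_0>0$ depends only on $n$ and $\chi$.
\end{lemma}

\begin{proof}
Any $n+1$ coordinates satisfy a polynomial relation on $\cC$. Take
$b_a=R^{u_a}$ with rationally independent $u_a$ and large $R$. One
monomial then dominates each of these relations on the torus $|z_a|=b_a$.
So no point of $\cC$ has $|z_a|=b_a$ for $n+1$ indices. This property
persists when $b_a$ is replaced by $c^{w_a}b_a$.

Put $x_a=\log|z_a/b_a|^2$. Taking $c$ and then $\eta$ small, we arrange
the following on $\cC$, and by uniform convergence on $B_2\subset M_i$.
If $x_a\le\eta$ for all $a$, then the point lies in $B_1$ and at most $n$
indices have $x_a\ge-\eta$.

Let $f$ be smooth and convex, with $f=0$ on $(-\infty,0]$ and
$f'=2/\min_aw_a$ on $[\eta,\infty)$. Set $\Psi=\sum_af(x_a)$, so that
$y_a=f'(x_a)$. Then $\xi\cdot y>1$ wherever some $x_a\ge\eta$, and
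\[
 (\ddb\Psi)^n=n!\sum_I\bigwedge_{a\in I}dy_a\wedge d\arg z_a.
\]
After multiplication by $\chi(\xi\cdot y)$, the $I$-th term vanishes
outside
\[
 U_I=\{|x_a|<\eta\text{ for }a\in I,\ x_b<\eta\text{ for }b\notin I\}.
\]
On $U_I$ we have $x_b<-\eta$ for $b\notin I$. Hence $y_b=0$ there, and
$(z_a)_{a\in I}$ maps $U_I$ properly to a product of annuli. If $m_I$ is
its degree, the $I$-th integral equals
$n!(2\pi)^nm_I\int_{\mathbb R_+^I}\chi(\sum_{a\in I}\xi_ay_a)\,dy$, which
has the stated form. The integrands are uniformly bounded with respect to
$\omega^n$ and converge on the regular set. So the integers $m_I$
converge to those of $\cC$, and they are eventually constant.
\end{proof}

The function $\mathsf V$ is convex and homogeneous of degree $-n$ on the
positive orthant. Its differential is
\begin{equation}\label{eq:dV}
 d\mathsf V_\lambda(\xi)
 =\int_{B_2}\chi'(\lambda\cdot y)(\xi\cdot y)(\ddb\Psi)^n.
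\end{equation}
The next lemma is the invariance of equivariant integrals, with error
terms.

\begin{lemma}\label{lem:local}
We have $\int\chi(\rho)=\mathsf V(\lambda)+O(E)$. Every smooth
$(1,0)$-field $Y$ on $B_2$ satisfies
\begin{equation}\label{eq:futaki}
 \int_{B_2}\chi'(\lambda\cdot y)\,Y\Psi\,(\ddb\Psi)^n
 =-\int\chi(\rho)\dv Y
 +O\bigl(E\|Y\|_{L^2}+\|\db Y\|_{L^1}\bigr).
\end{equation}
The same formula holds on $\cC$, with $\lambda=\mathbf w$ and $E=0$, if
$Y$ vanishes near the singular set.
\end{lemma}

\begin{proof}
For $0\le t\le1$, put
\[
 \psi_t=(1-t)\rho+t\Psi,\quad\theta_t=(1-t)\rho+t\lambda\cdot y,\quad
 \omega_t=\ddb\psi_t,\quad u=\Psi-\rho.
\]
The tensors $\partial\psi_t$ and $\omega_t$ are uniformly bounded, and
$\theta_t>1$ near $\partial B_2$. Define the $(0,1)$-form $Y^\flat$ by
$\iota_Y\omega_t=\sqrt{-1}Y^\flat$. Then
\[
 n\sqrt{-1}\,\partial u\wedge Y^\flat\wedge\omega_t^{n-1}
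 =(Yu)\,\omega_t^n.
\]
The function $\mathfrak e=|q|+\sum_a|Zz_a-\lambda_az_a|$ is $O(E)$ in
$L^2$, and
\begin{align*}
 \db\theta_t&=Z^\flat+O(\mathfrak e),&
 \partial_t\theta_t&=Zu+O(\mathfrak e),\\
 \db(Y\psi_t)&=Y^\flat+O(|\db Y|),&\partial_t(Y\psi_t)&=Yu.
\end{align*}
For $H=\chi(\theta_t)$ or $H=\chi'(\theta_t)Y\psi_t$, Stokes' theorem
gives
\[
 \frac d{dt}\int H\omega_t^n=\int\partial_tH\,\omega_t^n
 -n\int\sqrt{-1}\,\partial u\wedge\db H\wedge\omega_t^{n-1}.
\]
The main terms cancel. What remains is $O(\int\mathfrak e)$ in the first
case and $O(\int\mathfrak e|Y|+|\db Y|)$ in the second. Integrate in $t$
and use $\int\chi'(\rho)Y\rho=-\int\chi(\rho)\dv Y$.
\end{proof}

In particular,
\begin{equation}\label{eq:ThetaV}
 \Theta(j)=\mathsf V(\lambda)+O(E),\qquad\Theta_*=\mathsf V(\mathbf w),
\end{equation}
where the second identity is the limit of the first.

Fix a smooth point $x\in\cC\cap B_1$ and a set $I$ such that
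$(z_a)_{a\in I}$ are coordinates at $x$. Write $\xi_I=\sum_{a\in I}\xi_a$
and define $J$ by
\begin{equation}\label{eq:J}
 \textstyle\bigwedge_{a\in I}dz_a=J\,\Omega.
\end{equation}
Then $J^\nu$ is a single-valued holomorphic function. By
\eqref{eq:small}, $\Omega^\nu$ converges to a parallel section. Hence
$J^\nu$ converges to a nonzero element of $\cA$ of degree
$\nu(\mathbf w_I-n)$.

\subsection{The lower bound}
\begin{proposition}\label{prop:lower}
We have $\mathsf V(\lambda)\ge\mathsf V(\mathbf w)-CE$.
\end{proposition}

\begin{proof}
Let $\mathfrak t$ be the space of $\xi\in\mathbb R^N$ such that
$\xi\cdot A=\xi\cdot A'$ whenever the monomials $z^A$ and $z^{A'}$ are
not orthogonal on $\cC$. It contains $\mathbf w$, and finitely many of
these equations define it. On $M_i$ we have
$Zz^A=(\lambda\cdot A)z^A+O(E)$ in $L^2$. The symmetry of $Z$ then gives
$\lambda\cdot(A-A')\langle z^A,z^{A'}\rangle=O(E)$. Thus
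\begin{equation}\label{eq:t}
 \dist(\lambda,\mathfrak t)\le CE.
\end{equation}

Choose $A$ with $\langle J^\nu,z^A\rangle\ne0$ on $\cC$, and put
$\mathsf c(\xi)=\xi_I-\xi\cdot A/\nu$. Apply $\partial\circ\iota_Z$ to
\eqref{eq:J}. We have $\partial\iota_Z\Omega=(n+ZF)\Omega$, and
$\partial(Zz_a)=\lambda_adz_a+O(E)$ in $L^2$. Hence
$ZJ^\nu=\nu(\lambda_I-n)J^\nu+O(E)$ in $L^2$. Pairing with $z^A$ gives
\begin{equation}\label{eq:c}
 \mathsf c(\lambda)=n+O(E),\qquad\mathsf c(\mathbf w)=n.
\end{equation}

We now work on $\cC$ and fix $\xi\in\mathfrak t$. Monomials of different
$\xi$-weights are orthogonal, so the ideal of $\cC$ is $\xi$-homogeneous.
Thus $Y=\sum\xi_az_a\partial_a$ is tangent to $\cC$. Its divergence is
holomorphic and homogeneous of degree zero, hence constant. By
\eqref{eq:J}, the function $J^\nu$ has $\xi$-weight $\nu(\xi_I-\dv Y)$.
This weight must equal $\xi\cdot A$, so $\dv Y=\mathsf c(\xi)$.

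The field $Y$ is locally in $L^2$. To see this, take
$0\le f\in C_c^\infty(\C^N)$. The function
$\zeta\mapsto\int f\cdot(r^2\circ\exp\zeta Y)$ is smooth on $\C$, by a
change of variables. Its integrand is subharmonic in $\zeta$, with
$\partial_\zeta\partial_{\bar\zeta}$ equal to $f|Y|^2$ at $\zeta=0$.
Fatou's lemma for circle means gives $\int f|Y|^2<\infty$.

Let $\vartheta_k\to1$ be cutoffs that vanish near the singular set and
have $\|\nabla\vartheta_k\|_{L^2(B_2)}\to0$. Apply \eqref{eq:futaki} to
$\vartheta_kY$, and note that $Y\Psi=\xi\cdot y$. In the limit,
\[
 d\mathsf V_{\mathbf w}(\xi)=-\mathsf c(\xi)\Theta_*
 \qquad(\xi\in\mathfrak t).
\]
Together with \eqref{eq:t} and \eqref{eq:c}, this gives
$d\mathsf V_{\mathbf w}(\lambda-\mathbf w)=O(E)$. The proposition follows
from convexity.
\end{proof}

\subsection{The upper bound}
For the opposite inequality we construct a vector field on $M_i$ whose
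weights are $\mathbf w$. This uses the scales on both sides of $j$.

\begin{proposition}\label{prop:upper}
We have $\mathsf V(\mathbf w)\ge\mathsf V(\lambda)-CE$.
\end{proposition}

\begin{proof}
Call a quantity \emph{negligible} if it is $O(e^{-cd_j})$ for some $c>0$
independent of $i$. On $\{J\ne0\}\subset M_i$ the functions
$(z_a)_{a\in I}$ are local coordinates. They define the holomorphic field
\[
 Y=\sum_{a\in I}w_az_a\frac{\partial}{\partial z_a}.
\]

\emph{Step 1: relations.}
Let $h$ be a monomial in $z$, or $J^\nu$, and let $w$ be the degree of
its limit. Lemma~\ref{lem:V}(1) and the gradient estimate give
\[
 e^{w(k-j)}\|h\|_k\le Ce^{o(1)|k-j|}\qquad(|k-j|\le d_j/2).
\]
Iterate \eqref{eq:three} about $d_j/(2L)$ times. It follows that $h$ is
at negligible distance from $V_w$, uniformly on each fixed ball.

Choose monomials that form a basis of $\cA_w$. Their projections form a
uniformly nondegenerate basis of $V_w$. Hence $J^\nu$ differs negligibly
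from a $\mathbf w$-homogeneous polynomial in $z$ with bounded
coefficients. Likewise, every $\mathbf w$-homogeneous polynomial that
vanishes on $\cC$ is a limit of $\mathbf w$-homogeneous polynomials $P$
of the same degree for which $P(z)$ is negligible on $M_i$.

\emph{Step 2: the weights of $Y$.}
Choose $N-n$ homogeneous relations of $\cC$ whose Jacobian in the
variables $z_b$, $b\notin I$, is invertible at $x$. Let $P$ be a
perturbation of one of them, as in Step~1. Near $x$, both $Y(P(z))$ and
$\sum_aw_az_a\partial_aP(z)$ are negligible, the latter by Euler's
identity. Their difference is
$\sum_{b\notin I}\partial_bP\cdot(Yz_b-w_bz_b)$. Thus the functions
\begin{equation}\label{eq:defects}
 Yz_a-w_az_a\quad(1\le a\le N),\qquad
 YJ^\nu-\nu(\mathbf w_I-n)J^\nu
\end{equation}
are negligible on a ball of fixed radius near $x$.

If $g$ is one of them, Cramer's rule shows that $(Jg)^\nu$ is holomorphic
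and uniformly bounded on $B_8$. The weak Harnack inequality for
$C-\log|Jg|$ shows that $Jg$ is negligible on $B_3$. Put
$\ell=-\log|J|^2$ and $H=c_1d_j$, with $c_1>0$ small. On
$B_3\cap\{\ell\le3H\}$ we then have
\begin{equation}\label{eq:Y}
 Yz_a=w_az_a+O(e^{-H}),\qquad|Y\ell|\le C,\qquad
 \phi:=\mathbf w_I-YJ/J=n+O(e^{-H}).
\end{equation}
The holomorphic function $\phi$ is the divergence of $Y$ for the measure
$e^F\omega^n$. Note that $1/H\le CE$.

\emph{Step 3: cutting off the poles.}
The function $\ell$ is superharmonic, bounded below, and bounded near
$x$. So $\int_{B_3}|\ell|\le C$. Integrate the identity
$\Delta(2H-\ell)_+^2=2|\partial\ell|^2\mathbf 1_{\{\ell<2H\}}$ against a
cutoff with bounded Laplacian. Since
$|(2H-\ell)_+^2-4H^2|\le CH|\ell|$, we obtain
\begin{equation}\label{eq:ell}
 \int_{B_2\cap\{\ell<2H\}}|\partial\ell|^2\le CH,\qquad
 \Vol\bigl(B_3\cap\{\ell\ge H/2\}\bigr)\le C/H.
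\end{equation}

Fix $0\le f_0\in C_c^\infty(\C^N)$, equal to one near $z(\overline B_2)$
and zero near $z(\partial B_3)$. Let $\zeta\ge0$ be a fixed function with
bounded $C^2$ norm that vanishes on $[3,\infty)$, and put
$f=f_0(z)\zeta(\ell/H)$. We have $|Y|^2=Y\bar Y\rho$ and $Y\bar Y\ell=0$.
Two integrations by parts and \eqref{eq:Y} give
\[
 \int_{B_3}f|Y|^2e^F
 =\int_{B_3}\rho\,\bigl[(Y+\phi)(\bar Y+\bar\phi)f\bigr]e^F
 \le C\Vol(B_3\cap\operatorname{supp}f).
\]
Two choices of $\zeta$ yield
\begin{equation}\label{eq:YL2}
 \int_{B_2\cap\{\ell\le2H\}}|Y|^2\le C,\qquad
 \int_{B_2\cap\{H\le\ell\le2H\}}|Y|^2\le C/H.
\end{equation}

Set $Y'=\chi(\ell/2H)Y$, a smooth field on $B_2$. By \eqref{eq:ell} and
\eqref{eq:YL2},
\[
 \|Y'\|_{L^2}\le C,\qquad
 \|\db Y'\|_{L^1}\le CH^{-1}\cdot H^{1/2}\cdot H^{-1/2}\le CE.
\]
By \eqref{eq:small}, \eqref{eq:Y} and \eqref{eq:ell}, both $\dv Y'-n$ and
$Y'\Psi-\mathbf w\cdot y$ are $O(E)$ in $L^1(B_2)$. Now
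Lemma~\ref{lem:local} and \eqref{eq:dV} give
\[
 d\mathsf V_\lambda(\mathbf w)=-n\mathsf V(\lambda)+O(E)
 =d\mathsf V_\lambda(\lambda)+O(E).
\]
The proposition follows from convexity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loj}]
Propositions~\ref{prop:lower} and~\ref{prop:upper}, together with
\eqref{eq:ThetaV}, contradict \eqref{eq:contra}.
\end{proof}

\section{The complex Hessian estimate}\label{sec:schauder}

We combine the two preceding sections to sum the losses in
Proposition~\ref{prop:growth}.

\begin{proposition}\label{prop:sum}
Along the sequence fixed in Section~\ref{ss:ranges}, we have
$\sum_{j=0}^SQ_j\le C$.
\end{proposition}

\begin{proof}
Let $T\ge3$, and assume that some $d_j\ge16T$. By \eqref{eq:young}, there
are $j_1<S/2<j_2$ with $5T\le d_{j_1},d_{j_2}<8T$ and
\[
 \bar\ep_{j_1}+\bar\ep_{j_2}\le C(\mathsf E(T)/T)^{1/2}+CT^{-2}.
\]
Sum Lemma~\ref{lem:Theta} from $j_1$ to $j_2-1$. Bound
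$\Theta(j_2)-\Theta(j_1)$ by Theorem~\ref{thm:loj}, and bound the terms
$Q_k^2$ by Proposition~\ref{prop:gain}. Since
$\sum_{d_j\ge T}d_j^{-2}\le C/T$, we get
\[
 \mathsf E(16T)\le C(\mathsf E(T)/T)^{1/2}
 +C\mathsf m(T)^{\kappa/2}\mathsf E(T)+C/T.
\]
This also holds if no $d_j$ reaches $16T$. As $\mathsf m(T)\le1/T+o(1)$,
there is a fixed $T_0$ such that
\[
 \mathsf E(16T)\le\tfrac1{32}\mathsf E(T)+C/T\qquad(T\ge T_0).
\]
The $\ep_j$ are bounded, so $\mathsf E(T_0)\le\mathsf E(16T_0)+CT_0$.
Hence $\mathsf E(T_0)\le C$, and induction gives $\mathsf E(T)\le C/T$
for all $T$. In particular $\mathsf m(T)\le CT^{-1/2}$.
Proposition~\ref{prop:gain} now gives $\mathsf Q(T)\le CT^{-1-\kappa/4}$.
By Cauchy--Schwarz,
\[
 \sum_{T\le d_j<2T}Q_j\le CT^{-\kappa/8},
\]
which is summable over dyadic $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{int:schauder}]
Normalize $\|u\|_{L^\infty}+\|\Delta u\|_{C^\alpha}=1$. Subtract
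$\Delta u(p)\varphi/n$, with $\varphi$ from
Proposition~\ref{prop:DS}(1). Then $|u|\le C$ and
$|\Delta u|\le\dist(p,\cdot)^\alpha$ on $B(p,r_0)$. For $r\le r_0$, put
\[
 \mathsf I(r)^2=r^{-2n-4}\inf\Bigl\{\int_{B(p,r)}(u-f)^2:
 f\text{ pluriharmonic on }B(p,r)\Bigr\}.
\]
We claim that there are $\eta$ and $C$, depending only on $n,v,\alpha$,
such that every $\eta$-conical range $[a,b]$ satisfies
\begin{equation}\label{eq:range}
 \mathsf I(\tfrac12e^{-b})\le C\bigl(\mathsf I(2e^{-a})+1\bigr).
\end{equation}
Otherwise there are counterexamples with $\eta_i\to0$ and $C_i\to\infty$,
and a subsequence is as in Section~\ref{ss:ranges}. At scale $j$, the
function $u$ differs from its harmonic replacement on $B_3$ by at most
$Ce^{-\alpha j}$. Proposition~\ref{prop:growth} gives
\[
 \mathsf N(u,j+1)\le(1+CQ_j)\mathsf N(u,j)+Ce^{-\alpha j}.
\]
By Proposition~\ref{prop:sum}, $\mathsf N(u,S)\le C(\mathsf N(u,0)+1)$.
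At every scale $D\subset B_2$ and $t\ge\frac12$ on $B_{1/2}$, so
\eqref{eq:range} holds along the subsequence with a fixed constant. This
contradiction proves the claim.

The Bishop--Gromov ratio is monotone and bounded. Therefore every
interval $[0,b]$ is covered, apart from a set of bounded length, by a
bounded number of disjoint $\eta$-conical ranges. The bounds depend only
on $\eta$. Across the remaining gaps we use
$\mathsf I(r')\le(r/r')^{n+2}\mathsf I(r)$ for $r'\le r$. It follows that
$\mathsf I(r)\le C(n,v,\alpha)$ for all $r\le r_0$. Finally, Taylor
expansion in holomorphic coordinates at $p$ gives
$|\ddb u|(p)\le C(n)\liminf_{r\to0}\mathsf I(r)$.
\end{proof}

\section{Ricci curvature bounds}\label{sec:ricci}

If the Ricci curvature is much larger than the scalar curvature, we
rescale it to size one. The next proposition rules out the resulting
sequence.

\subsection{A blow-up argument}
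\begin{proposition}\label{prop:blowup}
Let $\omega_i(t)$, $t\in[-a_i,0]$, be K\"ahler--Ricci flows with
$a_i\to\infty$, such that $(M_i,\omega_i(0),p_i)$ is $v$-admissible.
Suppose that $|\Ric|\le1$ and $R\to0$ uniformly on
$B_{\omega_i(0)}(p_i,1)\times[-a_i,0]$. Then $|\Ric|(p_i,0)\to0$.
\end{proposition}

\begin{proof}
It suffices to prove this along a subsequence of any given subsequence.
On the unit ball the metrics are uniformly equivalent for $t\in[-1,0]$,
so they satisfy a uniform Sobolev inequality. We have
\begin{gather*}
 (\partial_t-\Delta)R=|\Ric|^2,\\
 (\partial_t-\Delta)|\partial R|^2
 =-|\nabla\nabla R|^2-|\nabla\bar\nabla R|^2
 +2\Re\langle\partial|\Ric|^2,\partial R\rangle.
\end{gather*}
The first equation bounds $\partial R$ locally in $L^2$ of spacetime.
Moser iteration for the second, with the last term integrated by parts,
gives $|\partial R|\le C$ on $B(p_i,\frac12)$ at time $0$. Since
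$R\to0$, interpolation shows that $R(\cdot,0)\to0$ in
$C^{1/2}(B(p_i,\frac14))$.

Let $F_i$ be given by Lemma~\ref{lem:Omega} at time $0$, so that
$\ddb F_i=\Ric(\omega_i(0))$ and $\Delta F_i=R$. Pass to a limit of the
spaces and of the Lipschitz functions $F_i$. For bounded $t$, the
function $\log(\omega_i(t)^n/\omega_i(0)^n)=\int_t^0R$ tends to zero
uniformly. In converging holomorphic charts on the regular set, we
therefore have, as currents,
\[
 \omega_i(-a)=\omega_i(0)+\int_{-a}^0\Ric(\omega_i(t))\,dt
 \longrightarrow\omega_\infty+a\,\ddb F_\infty.
\]
The limit is nonnegative for every $a>0$, so $F_\infty$ is
plurisubharmonic on the regular set. It is also harmonic, and hence
pluriharmonic there.

The singular set has codimension at least four, also in a local
holomorphic embedding, because holomorphic functions are Lipschitz. So
the continuous function $F_\infty$ is pluriharmonic on the normal limit
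space. By \cite[Lemma~4.6.1]{BG}, $F_\infty=\Re h$ near the base point,
with $h$ holomorphic. Lift $h$ to holomorphic functions $h_i$ by
Proposition~\ref{prop:DS}(2). On a ball of fixed radius,
$u_i=F_i-\Re h_i$ satisfies
\[
 \|u_i\|_{L^\infty}+\|\Delta u_i\|_{C^{1/2}}\to0,\qquad
 \ddb u_i=\Ric(\omega_i(0)).
\]
Multiply the metrics by a fixed integer and apply
Theorem~\ref{int:schauder}.
\end{proof}

\subsection{Finite-time singularities}
We use two known facts about the flow in Theorem~\ref{int:flow}. First,
$|R|\le C/(T-t)$ by \cite[Theorem~1.1]{JS}. Second, there are a
holomorphic map $\Phi\colon X\to W$ to a compact normal K\"ahler space
and a K\"ahler form $\theta$ on $W$ such that
$\lim_{t\to T}[\omega(t)]=[\Phi^*\theta]$. This follows from the
base-point-free theorem of Hacon--Xie \cite{HX}; see
\cite[Theorem~2.1]{JS}. The parabolic Schwarz lemma then gives
$\omega(t)\ge c\,\Phi^*\theta$; see \cite{SW}.

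\begin{proof}[Proof of Theorem~\ref{int:flow}]
Suppose that the bound fails. Choose $(p_i,t_i)$ with $t_i\to T$ and
\[
 A_i:=(T-t_i)|\Ric|(p_i,t_i)=\max_{X\times[0,t_i]}(T-t)|\Ric|
 \longrightarrow\infty.
\]
Put $k_i=\lceil A_i\rceil$, $\Lambda_i=k_i/(T-t_i)$ and
$\omega_i(t)=\Lambda_i\omega(t_i+t/\Lambda_i)$. For
$t\in[-\Lambda_it_i,0]$ these flows have $|\Ric|\le1$ and $|R|\le C/k_i$,
while $|\Ric|(p_i,0)\ge\frac12$. Perelman's noncollapsing theorem
\cite{Per} gives (A1).

We may assume that $\Phi(p_i)$ converges. Choose a Stein neighborhood $U$
of the limit on which $\theta$ has a potential, and set
$M=\Phi^{-1}(U)$. This K\"ahler manifold is weakly pseudoconvex, so it
has a complete K\"ahler metric \cite{Dem}. By the Schwarz lemma, the unit
ball of $\omega_i(0)$ about $p_i$ is relatively compact in $M$ for large
$i$.

By the $\partial\db$-lemma, $(\omega(t_i)-\Phi^*\theta)/(T-t_i)$ is the
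curvature of a metric on $-K_X$. Using the potential of $\theta$, we
obtain a metric on $-k_iK_X|_M$ with curvature $\omega_i(0)$. Thus (A2)
holds with the volume form $\omega_i(0)^n$. This contradicts
Proposition~\ref{prop:blowup}.
\end{proof}

\subsection{Shrinkers}
Every $n$-dimensional shrinker has $0\le R_\omega\le C_n$ by
\cite[Theorem~1.1]{LZ}, and entropy at least $-C_n$ by
\cite[Theorem~0.1]{Z}. The noncollapsing theorem of \cite{LW1} therefore
gives
\begin{equation}\label{eq:noncollapse}
 \Vol B(x,r)\ge c_nr^{2n}\qquad(x\in X,\ r\le1).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{int:shrinker}]
Suppose that there are shrinkers $(X_i,\omega,f)$ and points $x_i$ with
$|\Ric|(x_i)\to\infty$. The function $b=\sqrt{f+n}$ is proper \cite{CZ}
and $1$-Lipschitz. Starting from $x=x_i$, replace $x$ by $x'$ whenever
\[
 b(x')\le b(x)+|\Ric|(x)^{-1/2}\quad\text{and}\quad
 |\Ric|(x')>4|\Ric|(x).
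\]
The function $b$ stays bounded during this process, so the process stops
at some point $p_i$. Then $A_i:=|\Ric|(p_i)\to\infty$, and
$|\Ric|\le4A_i$ on $U_i=\{b\le b(p_i)+A_i^{-1/2}\}$.

Put $k_i=\lceil4A_i\rceil$, and let $\omega_i(t)$, $t\le0$, be the
self-similar flow with $\omega_i(0)=k_i\omega$. Its unit ball about $p_i$
at time $0$ lies in $U_i'=\{b\le b(p_i)+\frac12A_i^{-1/2}\}$. Backward in
time the scale factor increases, and the diffeomorphisms defining the
flow decrease $f$. Hence $|\Ric|\le1$ and $|R|\le C_n/k_i$ on
$U_i\times(-\infty,0]$, while $|\Ric|(p_i,0)\ge\frac18$. Condition (A1)
follows from \eqref{eq:noncollapse}.

The metric $(e^{-f}\omega^n)^{k_i}$ on $-k_iK_{X_i}$ has curvature
$\omega_i(0)$. Choose a smooth convex $\zeta$ with $0\le\zeta'\le1$, such
that $\zeta(f)=0$ on $U_i'$ and $\zeta'(f)=1$ outside $U_i$. The Ricci
form of $e^{-\zeta(f)}\omega_i(0)^n$ is
\[
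 (1-\zeta')\Ric(\omega)+\zeta'\omega
 +\zeta''\sqrt{-1}\,\partial f\wedge\db f
 \ge-4A_i\omega\ge-\omega_i(0).
\]
Thus (A2) holds, and we again contradict Proposition~\ref{prop:blowup}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{int:cor}]
After rescaling to unit radius, the balls in question are noncollapsed
and lie in manifolds with uniformly bounded Ricci curvature. The integral
bounds are then the $L^2$ curvature estimate of Jiang--Naber \cite{JN}.
By \cite{MW}, the curvature of a shrinker with bounded Ricci curvature
grows at most polynomially.
\end{proof}

\section{Conjectures}\label{sec:conj}

The polarization in Theorem~\ref{int:schauder} provides potentials on
balls of definite size. Without it there may be small compact curves, and
such potentials need not exist. We expect the estimate to survive.

\begin{conjecture}
Theorem~\ref{int:schauder} holds under (A1) alone.
\end{conjecture}

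Song--Tian \cite{SoT} continue the flow past a birational contraction, in
general on a singular variety. Our argument does not cover this
continuation.

\begin{conjecture}
For $t>T$ close to $T$, the continued flow satisfies $|\Ric|\le C/(t-T)$
on its smooth locus.
\end{conjecture}

\begin{thebibliography}{LOQW}
\small
\bibitem[Ber]{Ber} B. Berndtsson, \emph{Weighted estimates for the
$\db$-equation}, Complex analysis and geometry (Columbus, 1999),
de Gruyter, 2001.
\bibitem[BG]{BG} S. Boucksom and V. Guedj, \emph{Regularizing properties
of the K\"ahler--Ricci flow}, Lecture Notes in Math. 2086, Springer,
2013.
\bibitem[CC]{CC} J. Cheeger and T. Colding, \emph{Lower bounds on Ricci
curvature and the almost rigidity of warped products}, Ann. of Math. 144
(1996).
\bibitem[CCHZ]{CCHZ} C. Cifarelli, R. Conlon, M. Hallgren and J. Zhang,
\emph{Finite time singularities of the Ricci flow on compact K\"ahler
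surfaces are of Type I}, arXiv:2609.16733.
\bibitem[CM]{CM} T. Colding and W. Minicozzi, \emph{On uniqueness of
tangent cones for Einstein manifolds}, Invent. Math. 196 (2014).
\bibitem[CN]{CN} J. Cheeger and A. Naber, \emph{Regularity of Einstein
manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).
\bibitem[CS]{CS} S.-K. Chiu and G. Sz\'ekelyhidi, \emph{Higher regularity
for singular K\"ahler metrics}, Duke Math. J. 172 (2023).
\bibitem[CZ]{CZ} H.-D. Cao and D. Zhou, \emph{On complete gradient
shrinking Ricci solitons}, J. Differential Geom. 85 (2010).
\bibitem[Dem]{Dem} J.-P. Demailly, \emph{Estimations $L^2$ pour
l'op\'erateur $\db$ d'un fibr\'e vectoriel holomorphe semi-positif
au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci.
\'Ec. Norm. Sup. 15 (1982).
\bibitem[DF]{DF} H. Donnelly and C. Fefferman, \emph{$L^2$-cohomology and
index theorem for the Bergman metric}, Ann. of Math. 118 (1983).
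\bibitem[DS1]{DS1} S. Donaldson and S. Sun, \emph{Gromov--Hausdorff
limits of K\"ahler manifolds and algebraic geometry}, Acta Math. 213
(2014).
\bibitem[DS2]{DS2} S. Donaldson and S. Sun, \emph{Gromov--Hausdorff
limits of K\"ahler manifolds and algebraic geometry, II}, J. Differential
Geom. 107 (2017).
\bibitem[H\"or]{Hor} L. H\"ormander, \emph{$L^2$ estimates and existence
theorems for the $\db$ operator}, Acta Math. 113 (1965).
\bibitem[HS]{HS} H.-J. Hein and S. Sun, \emph{Calabi--Yau manifolds with
isolated conical singularities}, Publ. Math. IH\'ES 126 (2017).
\bibitem[HX]{HX} C. Hacon and L. Xie, \emph{On the K\"ahler MMP and the
transcendental base-point-free theorem}, arXiv:2607.24986.
\bibitem[JN]{JN} W. Jiang and A. Naber, \emph{$L^2$ curvature bounds on
manifolds with bounded Ricci curvature}, Ann. of Math. 193 (2021).
\bibitem[JS]{JS} W. Jian and J. Song, \emph{Type I estimates for the
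K\"ahler--Ricci flow I}, arXiv:2609.39620.
\bibitem[LOQW]{LOQW} F. Li, J. Ou, Y. Qu and G. Wu, \emph{Curvature
estimates for gradient shrinking Ricci solitons}, arXiv:2611.11799.
\bibitem[LS1]{LS1} G. Liu and G. Sz\'ekelyhidi, \emph{Gromov--Hausdorff
limits of K\"ahler manifolds with Ricci curvature bounded below},
arXiv:1804.08567.
\bibitem[LS2]{LS2} G. Liu and G. Sz\'ekelyhidi, \emph{Gromov--Hausdorff
limits of K\"ahler manifolds with Ricci curvature bounded below, II},
arXiv:1903.04390.
\bibitem[LTZ]{LTZ} Yan Li, G. Tian and X. Zhu, \emph{Singular limits of
K\"ahler--Ricci flow on Fano $G$-manifolds}, arXiv:1807.09167.
\bibitem[LW1]{LW1} Yu Li and B. Wang, \emph{Heat kernel on Ricci
shrinkers}, Calc. Var. Partial Differential Equations 59 (2020).
\bibitem[LW2]{LW2} Yu Li and B. Wang, \emph{On K\"ahler Ricci shrinker
surfaces}, arXiv:2301.09784.
\bibitem[LZ]{LZ} Yu Li and J. Zhang, \emph{Scalar curvature bounds and
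tangent cones for K\"ahler--Ricci shrinkers}, arXiv:2610.05643.
\bibitem[MSY]{MSY} D. Martelli, J. Sparks and S.-T. Yau,
\emph{Sasaki--Einstein manifolds and volume minimisation}, Comm. Math.
Phys. 280 (2008).
\bibitem[MW]{MW} O. Munteanu and M.-T. Wang, \emph{The curvature of
gradient Ricci solitons}, Math. Res. Lett. 18 (2011).
\bibitem[Per]{Per} G. Perelman, \emph{The entropy formula for the Ricci
flow and its geometric applications}, arXiv:math/0211159.
\bibitem[SoT]{SoT} J. Song and G. Tian, \emph{The K\"ahler--Ricci flow
through singularities}, Invent. Math. 207 (2017).
\bibitem[ST]{ST} N. \v Se\v sum and G. Tian, \emph{Bounding scalar
curvature and diameter along the K\"ahler Ricci flow (after Perelman)},
J. Inst. Math. Jussieu 7 (2008).
\bibitem[SW]{SW} J. Song and B. Weinkove, \emph{An introduction to the
K\"ahler--Ricci flow}, Lecture Notes in Math. 2086, Springer, 2013.
\bibitem[TZ]{TZ} G. Tian and Z. Zhang, \emph{Regularity of
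K\"ahler--Ricci flows on Fano manifolds}, Acta Math. 216 (2016).
\bibitem[XZ]{XZ} T. Xu and Z. Zhang, \emph{Collapsed finite time
singularities of the K\"ahler--Ricci flow on complex surfaces are of
Type I}, arXiv:2609.18834.
\bibitem[Z]{Z} J. Zhang, \emph{Some uniform estimates for
K\"ahler--Ricci shrinkers}, arXiv:2608.30779.
\end{thebibliography}
\end{document}
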